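\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\E}{\mathbb{E}}
\newcommand{\KL}{\operatorname{KL}}
\newcommand{\law}{\operatorname{law}}
\newcommand{\Tr}{\operatorname{Tr}}

\title{Must Broadcast Flood?\\ Deterministic Message Bounds without Ramsey Theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study broadcast in a network with $n$ vertices and $m$ edges in which every
vertex knows the identifiers of its neighbors (the $\mathrm{KT}_1$ CONGEST
model). In 1990, Awerbuch, Goldreich, Peleg and Vainish proved that $\Omega(m)$
messages are necessary, but for general algorithms their Ramsey argument needs
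a huge identifier space. With identifiers of $O(\log n)$ bits, King, Kutten and
Thorup achieved $O(n\log n)$ messages using randomness. For deterministic
algorithms with polynomially many rounds, to our knowledge, no superlinear
lower bound was known.

We settle the deterministic problem when the source alone starts the
computation, in both synchronous and asynchronous networks. With identifiers
$1,\dots,n$, the message complexity is
$$
        \Theta\!\left(\frac{m\log(n^2/m)}{\log n}\right).
$$
Thus flooding is optimal whenever $m\le n^{2-\Omega(1)}$. When all vertices
start together, we prove that $\Omega(n^{13/12}/\log^4n)$ messages are
necessary. Hence the near-linear algorithms for broadcast, spanning tree and
minimum spanning tree cannot be derandomized. As in He's recent work on
Yao's table problem, both proofs replace Ramsey theory by counting inside
transcript rectangles.
\end{abstract}

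\newpage
\tableofcontents
\newpage

\section{Introduction}

Broadcast is among the most basic tasks in a network: one vertex holds a token,
and every other vertex must receive it. Flooding solves the problem with $O(m)$
messages. In the $\mathrm{KT}_1$ model, each vertex knows the identifiers of
its neighbors, so it might hope to skip edges that lead to vertices already
reached. With unbounded messages this works, because the token can carry the
list of visited vertices. The interesting case is that of $O(\log n)$-bit
messages.

Awerbuch, Goldreich, Peleg and Vainish \cite{AGPV90} proved that
comparison-based algorithms need $\Omega(m)$ messages. They extended the bound
to general time-bounded algorithms by Ramsey's theorem: a large enough
identifier space has a subset on which the algorithm depends only on the order
of the identifiers. This says nothing about the usual identifier space of size
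$n^{O(1)}$; see the discussion in \cite{PPPR21}. The restriction turned out to
matter. King, Kutten and Thorup \cite{KKT15} hashed the identifiers and built a
spanning tree with $O(n\log n)$ messages. Their algorithm is randomized, and so
the deterministic case remained:
\begin{quote}
    Can a deterministic algorithm compute with short identifiers to avoid
    flooding, or does the bound of 1990 hold without its Ramsey assumption?
\end{quote}
We answer this up to a constant factor when vertices are woken by the broadcast
itself. When all vertices start together, as in \cite{KKT15}, we prove a
polynomial gap between deterministic and randomized algorithms.

\subsection{Results}

The vertex set is $[n]=\{1,\dots,n\}$, a vertex is its own identifier, and $n$
is known. Lower bounds in this setting also hold for every larger identifier
space. In the \emph{single-start} model, a vertex other than the source is
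silent until it receives a message. In the \emph{simultaneous-start} model,
every vertex may send from the first round. We write $b$ for the number of bits
in a message and $R$ for the number of rounds.

\begin{theorem}[Single-start lower bound]\label{thm:single}
Let $2n\le m\le\binom n2$. A deterministic single-start algorithm that
broadcasts on all connected graphs on $[n]$ with at most $m$ edges sends
$$
        \Omega\!\left(\frac{m\log(n^2/m)}{b+\log n+\log R}\right)
$$
messages on one of them.
\end{theorem}

For $b=O(\log n)$, $R=n^{O(1)}$ and $m\le n^{2-\Omega(1)}$, this is $\Omega(m)$.
The theorem covers asynchronous algorithms with no assumption on time: wake
only the source and use unit delays, so that the number of rounds is at most
the number of messages. In synchronous networks the term $\log R$ is necessary.
A depth-first search can encode its visited set in the delay between two
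messages, and then it uses $O(n)$ messages and $2^{O(n)}$ rounds.

\begin{theorem}[Simultaneous-start lower bound]\label{thm:simul}
A deterministic simultaneous-start algorithm that broadcasts on all connected
graphs on $[n]$ sends
$$
        \Omega\!\left(\frac{n^{13/12}}{(b+\log n+\log R)\log^3n}\right)
$$
messages on one of them. Moreover, a deterministic coordinator that decides
connectivity by talking privately to the vertices exchanges
$\Omega(n^{13/12}/\log^3n)$ bits, with any number of rounds.
\end{theorem}

A spanning tree allows broadcast with $O(n)$ further messages and rounds. Hence
both message bounds hold for constructing a spanning tree or a minimum spanning
tree. Our last result shows that Theorem~\ref{thm:single} is tight at every
density.

\begin{theorem}[Matching algorithm]\label{thm:upper}
There is a deterministic single-start broadcast algorithm with $b=O(\log n)$
that sends $O(m\log(n^2/m)/\log n)$ messages on every connected graph on $[n]$
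with $m$ edges. It works asynchronously, and takes $O(n^2)$ rounds in a
synchronous network.
\end{theorem}

We do not determine the simultaneous-start complexity. It lies between
$n^{13/12}/\log^4n$ and $n^2/\log n$, up to constant factors.

\begin{table}[htbp]
\centering\small
\begin{tabular}{@{}llll@{}}
\toprule
Algorithms & Known algorithm & Previous lower bound & This work\\
\midrule
Comparison-based & $O(m)$ & $\Omega(m)$ \cite{AGPV90} & --\\
Randomized, simultaneous & $O(n\log n)$ \cite{KKT15} & $\Omega(n)$ & --\\
Deterministic, single & $O(\min\{m,\frac{n^2}{\log n}\})$ & $\Omega(n)$
  & $\Theta\bigl(\frac{m\log(n^2/m)}{\log n}\bigr)$\\[3pt]
Deterministic, simultaneous & $O(\min\{m,\frac{n^2}{\log n}\})$ & $\Omega(n)$
  & $\Omega\bigl(\frac{n^{13/12}}{\log^4n}\bigr)$\\
\bottomrule
\end{tabular}
\caption{Messages needed for broadcast with identifiers $[n]$, messages of
$\Theta(\log n)$ bits and polynomially many rounds. The bound $O(n^2/\log n)$
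comes from a depth-first search that carries its visited set. The last lower
bound is for unrestricted $m$.}
\end{table}

\subsection{Related work}

\paragraph{Replacing Ramsey theory by counting.}
Our starting point is the work of He \cite{He26} on Yao's table problem
\cite{Yao81}, where the previous bounds also needed a universe of Ramsey size.
That paper fixes the small part of the table that a query sees, uses the
rectangle property to restrict the inputs compatible with it, bounds their
density by a counting lemma, and sums over what was fixed. Our single-start proof has a similar outline.
The counting lemmas we need are different, and we prove them here.

\paragraph{Previous work in the $\mathrm{KT}_1$ model.}
The randomized algorithm of \cite{KKT15} has been extended to asynchronous
networks in which all vertices wake at the start \cite{MK18}, and to trade-offs
between time and messages \cite{GK18,GP18,IKM26}. Lower bounds that allow
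arbitrary computation on short identifiers are known for fast algorithms, for
example for spanners \cite{Rob21} and for wake-up \cite{RT24}. They do not
apply to broadcast in an arbitrary polynomial number of rounds. The use of
delays to encode information is also discussed in \cite{Rob21}.

\paragraph{Distributed sketching.}
In this model, every vertex sends one message to a referee. With shared
randomness, connectivity takes $\Theta(\log^3n)$ bits per vertex
\cite{AGM12,NY19,Yu21}. Robinson and Tan \cite{RT26} proved that a
deterministic protocol needs a message of $\Omega(n^{1/3})$ bits. This is the
result closest to Theorem~\ref{thm:simul}. Their bound per vertex is larger than
ours, but it concerns the longest message in a single round, whereas we must
bound total communication under unlimited interaction. From
\cite{NY19,Yu21,RT26} we borrow the idea of a small set of shared vertices that
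cannot report on many gadgets. Giving each vertex a private partner, as we do
in Section~\ref{sec:simul}, also appears in \cite{HL26}.

\paragraph{Other tools.}
Section~\ref{sec:single} combines a dimension argument in the style of Frankl
and Pach \cite{FP83} with a degree argument of the kind that Alon, Friedland
and Kalai \cite{AFK84} used to find regular subgraphs.
Lemma~\ref{lem:pin} is a version of the conditioning argument of Montanari
\cite{Mon08} and of Raghavendra and Tan \cite{RaT12}.

\subsection{Proof ideas}

The Ramsey argument makes the algorithm behave alike on all identifiers in some
set. We need much less. Run the algorithm on a disconnected graph, and call
what a vertex sends and receives its \emph{label}. It suffices to find a
connected graph in which every vertex has a neighborhood compatible with its
label. A short label is compatible with many neighborhoods. The difficulty is
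that the two ends of each edge must agree on whether it is present.

\paragraph{Single start.}
Attach the source to a clique with random identifiers, and leave the other
vertices asleep. We want to cut a nonempty set of clique edges and reconnect
their loose ends to sleeping vertices. Each clique vertex tolerates certain
sets of cut edges. A counting lemma shows that, for all but a small fraction of
the identifier assignments, these sets contain the support of a low-degree
polynomial that is nonzero at the empty set. The fraction is small enough to
sum over all short labels. The product of these polynomials has degree less
than the number of edges, so it is nonzero at a second point. That point is a
set of edges that all vertices tolerate.

\paragraph{Simultaneous start.}
Now both sides of the cut are awake, and both must be fooled. We use a random
bipartite graph with two components. A vertex $u$ can exchange some of its
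neighbors for vertices on the other side without changing its label. Each
affected vertex hides the change by adjusting its edges to a small common set,
the \emph{hub}. Only the hub can notice such a move.

We choose the move so that, seen from the hub, it could equally be the reverse
move in a graph where $u$ lies on the other side. With many moves available,
the labels of the hub are too short to determine all their directions. It
follows that some nonempty set of moves goes unnoticed. Most of the work goes
into proving this symmetry, since interaction lets every label depend on the
whole graph.

\section{Preliminaries}

\paragraph{The model.}
Vertex $v$ knows $n$, $v$ and its neighborhood $N(v)\subseteq[n]$. In each round
it may send at most one message of at most $b$ bits to each neighbor. Local
computation is unrestricted. The source is vertex $1$, and only a vertex that
holds the token can pass it on. Fix a deterministic algorithm that completes
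the broadcast within $R$ rounds and $M$ messages on every graph in a class
$\mathcal G$ of connected graphs. On such a graph, the edges that carry
messages connect $[n]$, so $M\ge n-1$. We let a vertex stay silent in any
situation for which the algorithm is undefined.

\paragraph{Labels.}
Run the algorithm on any graph $G$ on $[n]$, connected or not. Let $\rho\le R$
be maximal such that at most $M$ messages are sent in the first $\rho$ rounds.
The \emph{label} $\ell_v(G)$ consists of $\rho$ and the messages that $v$ sends
and receives in these rounds, each with its round, direction and other
endpoint. If $\rho<R$, it also contains the number of messages that $v$ sends
in round $\rho+1$. The \emph{transcript} is $\tau(G)=(\ell_v(G))_{v\in[n]}$.
With a prefix-free encoding of labels, every $G$ satisfies
\begin{equation}\label{eq:T}
        \sum_v|\ell_v(G)|\le T,
        \qquad\text{where}\quad T=O\bigl(M(b+\log n+\log R)\bigr).
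\end{equation}
Let $A_v(\ell)$ be the set of neighborhoods compatible with $\ell$. These are
the sets that contain all other endpoints named in $\ell$ and on which $v$,
given the incoming messages of $\ell$, sends exactly what $\ell$ records. The
\emph{rectangle} of $G$ is $\prod_vA_v(\ell_v(G))$. Its elements are tuples of
sets and need not come from a graph.

\begin{lemma}[Rectangle property]\label{lem:rect}\leavevmode
\begin{enumerate}
\item[(a)] The tuple of neighborhoods of $G$ lies in the rectangle of $G$.
\item[(b)] If $\tau(G)\ne\tau(G')$, the rectangles of $G$ and $G'$ are disjoint.
\item[(c)] If $G$ is disconnected, no graph of $\mathcal G$ lies in its rectangle.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) holds by definition. For (b), suppose that a tuple lies in both
rectangles, and let $\rho\le\rho'$ be the two cutoffs. By induction on rounds,
the transcripts list the same messages through round $\rho$. If $\rho<\rho'$,
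they also agree on the number of messages in round $\rho+1$. The total through
this round exceeds $M$ in the first transcript and does not in the second,
which is impossible. So $\rho=\rho'$ and the transcripts are equal.

For (c), a graph in the rectangle repeats the execution on $G$ through round
$\rho$. If $\rho<R$, it exceeds $M$ messages in the next round. If $\rho=R$,
all its messages use edges of $G$, and these do not connect $[n]$.
\end{proof}

\paragraph{Coordinator protocols.}
A coordinator has no input. It repeatedly chooses a vertex, sends it a nonempty
string privately, and receives a reply. In the end it announces whether the
graph is connected. Let $\ell_v$ be its conversation with $v$. A tuple of
neighborhoods produces a given transcript exactly when it lies in the
corresponding rectangle. Hence Lemma~\ref{lem:rect} holds with $\mathcal G$ the
class of all connected graphs, and the total label length is linear in $n$ plus
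the number of bits exchanged.

\paragraph{Information-theoretic conventions.}
Logarithms have base $2$, and $n$ is sufficiently large. We write $H$, $I$ and
$\KL$ for entropy, mutual information and relative entropy (divergence). For a
random graph, prefix-freeness gives $H(\ell_v)\le\E|\ell_v|$. We write
$U\approx U'$ if the laws of $U$ and $U'$ have total variation distance $o(1)$.
This relation is preserved by applying the same randomized map to both sides.
By Pinsker's inequality, replacing a conditional law by one from which it has
expected divergence $o(1)$ changes the joint law by $o(1)$. We use the
following form of Shearer's inequality \cite{CGFS86}.

\begin{lemma}[Sampling coordinates]\label{lem:sample}
Let $\pi$ be a law on a finite product space and let $\nu$ be a product law.
If a random set $J$ contains each coordinate with probability at most $\gamma$,
then the marginals on $J$ satisfy
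$\E_J\KL(\pi_J\|\nu_J)\le\gamma\KL(\pi\|\nu)$.
\end{lemma}

\begin{proof}
Let $U\sim\pi$ and $d_i=\E\KL(\law(U_i\mid U_{<i})\|\nu_i)$. The chain rule
gives $\sum_id_i=\KL(\pi\|\nu)$. Together with convexity, it also gives
$\KL(\pi_J\|\nu_J)\le\sum_{i\in J}d_i$ for every fixed $J$.
\end{proof}

\section{The single-start lower bound}\label{sec:single}

We first measure how tightly a set of compatible neighborhoods constrains one
of its members. We identify subsets of $[d]$ with points of $\{0,1\}^d$.

\begin{definition}[Traces and rigidity]
Let $x\in A\subseteq[K]^d$. The \emph{traces} of $A$ at $x$ are the sets in
$$
        \Tr_x(A)=\bigl\{\{j:y_j\ne x_j\}:y\in A\bigr\}.
$$
The \emph{rigidity} $\delta(x,A)$ is the least degree of a real polynomial on
$\{0,1\}^d$ that is nonzero at $\emptyset$ and vanishes outside $\Tr_x(A)$.
\end{definition}

The indicator of $\emptyset$ is such a polynomial, so $\delta(x,A)\le d$. The
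counting lemma says that no set has many points of large rigidity.

\begin{lemma}[Counting rigid points]\label{lem:count}
For every $K\ge2$ and $A\subseteq[K]^d$,
$$
        K^{-d}\sum_{x\in A}K^{\delta(x,A)}\le2^d.
$$
\end{lemma}

\begin{proof}
Fix $1\le j\le d$ and a point $x\in A$ with $\delta(x,A)\ge j$. Every
polynomial of degree less than $j$ that vanishes outside $\Tr_x(A)$ also
vanishes at $\emptyset$. So, on polynomials of degree less than $j$, evaluation
at $\emptyset$ is a linear combination of evaluations outside $\Tr_x(A)$.
Equivalently, some function $f:\{0,1\}^d\to\mathbb R$ is orthogonal to all
these polynomials, has $f(\emptyset)=1$, and vanishes on all nonempty traces.

The Fourier expansion of $f$ uses only characters of degree at least $j$.
Therefore $g(S)=(-1)^{|S|}f(S)$ has degree at most $d-j$. Define
$$
        g_x(y)=g(\{i:y_i\ne x_i\}),\qquad y\in[K]^d.
$$
Then $g_x(x)=1$ and $g_x(y)=0$ for all other $y\in A$. Hence the functions
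$g_x$, over all $x\in A$ of rigidity at least $j$, are linearly independent.

Each $g_x$ is a sum of functions of at most $d-j$ coordinates. Take a basis of
$\mathbb R^{[K]}$ that contains the constant function. The products of basis
functions with at most $d-j$ nonconstant factors span all the $g_x$, so
$$
        \frac{|\{x\in A:\delta(x,A)\ge j\}|}{K^d}
        \le K^{-d}\sum_{i\le d-j}\binom di(K-1)^i
        =\Pr[\beta\ge j],
$$
where $\beta$ is binomial with parameters $d$ and $1/K$. This also holds for
$j=0$. The sum in the lemma, including its factor $K^{-d}$, is thus at most
$\E K^\beta=(2-1/K)^d$.
\end{proof}

\paragraph{The disconnected graphs.}
Let $k,K\ge2$ with $kK\le n-1$, and fix disjoint sets
$B_1,\dots,B_k\subseteq\{2,\dots,n\}$ of size $K$. For $x\in\prod_iB_i$, the
graph $G_x$ consists of a clique on $x_1,\dots,x_k$, the edge $\{1,x_1\}$, and
a path through all remaining vertices.

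Write $\ell^i=\ell_{x_i}(G_x)$. Let $A^i$ be the set of all
$y\in\prod_{j\ne i}B_j$ whose entries, together with the source if $i=1$, form
a neighborhood in $A_{x_i}(\ell^i)$. This set depends only on $x_i$ and
$\ell^i$, and it contains $x_{-i}=(x_j)_{j\ne i}$. Put
$\delta_i(x)=\delta(x_{-i},A^i)$.

\begin{lemma}[Rigidity constraint]\label{lem:constraint}
Suppose that the algorithm is single-start and that $\mathcal G$ contains all
connected graphs with at most $k^2+n$ edges. Then, for every $x$,
$$
        \sum_{i=1}^k\delta_i(x)\ge\binom k2.
$$
\end{lemma}

\begin{proof}
Suppose not, and let $P_i$ be a polynomial attaining $\delta_i(x)$. For a graph
$D$ on $[k]$, let $D_i$ be the neighborhood of $i$, and put
$P(D)=\prod_iP_i(D_i)$. This is a polynomial of degree less than $\binom k2$ in
the $\binom k2$ edge indicators of $D$. Every monomial misses a variable, so
$\sum_D(-1)^{|D|}P(D)=0$. Since $P(\emptyset)\ne0$, some nonempty $D$ has
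$P(D)\ne0$. For each $i$ there is then a point $y^i\in A^i$ that differs from
$x_{-i}$ exactly on $D_i$.

Form $G'$ from $G_x$ as follows. For each $\{i,j\}\in D$, delete the edge
$\{x_i,x_j\}$ and add the edges $\{x_i,y^i_j\}$ and $\{x_j,y^j_i\}$. Both new
edges end on the path. Hence $G'$ is connected, and it has at most $k^2+n$
edges.

The new neighborhood of $x_i$ is the one given by $y^i$, so it is compatible
with $\ell^i$. The source keeps its neighborhood. A path vertex receives no
message in $G_x$, so every neighborhood is compatible with its label. Thus $G'$
lies in the rectangle of $G_x$, contrary to Lemma~\ref{lem:rect}(c).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:single}]
Take $k=\lfloor\sqrt m/8\rfloor$ and $K=\lfloor(n-1)/k\rfloor$. Then
$k^2+n\le m$ and $K\ge4n/\sqrt m$. Choose $x$ uniformly. Fix $i$ and condition
on $x_i$. Apply Lemma~\ref{lem:count} to each possible label, and sum over
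labels using Kraft's inequality:
$$
        \E\bigl[2^{-|\ell^i|}K^{\delta_i(x)}\bigr]
        \le\sum_\ell2^{-|\ell|}\,2^{k-1}\le2^{k-1}.
$$
Jensen's inequality gives $\E[\delta_i(x)]\log K\le\E|\ell^i|+k-1$. Summing
over $i$ and using Lemma~\ref{lem:constraint}, we obtain
$$
        T\ge\binom k2(\log K-2)
        \ge\frac12\binom k2\log\frac{n^2}{m}
        =\Omega\!\left(m\log\frac{n^2}{m}\right).
$$
The theorem follows from \eqref{eq:T}.
\end{proof}

\section{The simultaneous-start lower bound}\label{sec:simul}

This section uses only Lemma~\ref{lem:rect}, for the class of all connected
graphs, and the bound $T$ on total label length. It therefore treats broadcast
algorithms and coordinator protocols together. We rescale $n$ so that the
network has between $4n$ and $4n+3$ vertices, and put
$$
        t=\lfloor n^{1/12}/\log^3n\rfloor,\qquad L=\lceil\log^2n\rceil.
$$
We assume $T\le tn$ and derive a contradiction. The other parameters are
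\begin{gather*}
        q=tL,\qquad p=\frac1{t^2L^4},\qquad k=\frac qp=t^3L^5,\qquad
        k^+=ktL=t^4L^6,\\
        s=k^+tL=t^5L^7,\qquad r=stL=t^6L^8,\qquad h=\frac n{2tL^2}.
\end{gather*}
Note that $t^{12}L^{16}=o(n)$.

\paragraph{The random graph.}
Fix disjoint vertex sets $V$ and $W$ of size $n$, called \emph{rows} and
\emph{columns}. A \emph{line} is a row or a column. Give each line $y$ an
independent uniform \emph{side} $\sigma_y\in\{0,1\}$. Join each row to each
column on the same side independently with probability $p$, and let $X$ be the
resulting $V\times W$ adjacency matrix. The law of any part of $X$ given the
sides is its \emph{prior}. It is a product law.

Join each line to its own fixed partner vertex. On each side, join the partners
by a path in increasing order. Attach the at most three remaining vertices to
one fixed partner. This defines $G$. If both sides are used, then $G$ has two
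components. Changing $X$ in any way that creates an edge between the sides
makes the graph connected. We suppress the partner when writing the
neighborhood of a line. Since $T\le tn$, the label of a uniform row, or of a
uniform column, has expected length at most $t$.

\paragraph{Proof overview.}
Lemma~\ref{lem:block} lets us resample the lines in a submatrix independently,
each subject to its own label. Lemma~\ref{lem:pin} fixes a little global
information, after which a random column is almost independent of any further
small observation. We then define a random trial that proposes one move, and
show that its direction is hidden. A count over $r$ trials finishes the proof.

\medskip
Fix a block $S\times\Gamma\subseteq V\times W$. Its \emph{exterior} $Y$
consists of all sides, the transcript $\tau(G)$, and the entries of $X$ outside
the block. The \emph{segment} of a line $y\in S\cup\Gamma$ is its part inside
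the block. Draw a new segment from the prior, keep the rest of the line, and
let $\alpha_y$ be the probability that the result lies in $A_y(\ell_y)$. The
\emph{fiber law} $\nu_y$ is the prior of the segment conditioned on this event.
Both $\alpha_y$ and $\nu_y$ are determined by $Y$.

\begin{lemma}[Resampling a block]\label{lem:block}
For every $y\in S\cup\Gamma$, we have $\E\log(1/\alpha_y)\le H(\ell_y)$.
Moreover,
$$
        \E\KL\Bigl(\law(X_{S,\Gamma}\mid Y)\,\Big\|\,
        \bigotimes_{w\in\Gamma}\nu_w\Bigr)\le\sum_{v\in S}H(\ell_v),
$$
and the same holds with rows and columns exchanged.
\end{lemma}

\begin{proof}
Condition on the sides and the entries outside the block; on average this does
not increase entropy. By Lemma~\ref{lem:rect}(a), each value of $\ell_y$ has
probability at most the corresponding $\alpha_y$. This gives the first claim.

The transcript is now a function of the block. Let $P(\tau)$ be its
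probability. Given $\tau$, the divergence in the lemma equals
$\log(\prod_{w\in\Gamma}\alpha_w/P(\tau))$. Next, give every line of
$S\cup\Gamma$ an independent segment drawn from its prior, without requiring
rows and columns to agree. For each $\tau$ with $P(\tau)>0$, the resulting
tuple lies in the rectangle of $\tau$ with probability
$\prod_{y\in S\cup\Gamma}\alpha_y$. These probabilities sum to at most $1$, by
Lemma~\ref{lem:rect}(b). Jensen's inequality gives
$$
        \E\log\frac{\prod_{w\in\Gamma}\alpha_w\prod_{v\in S}\alpha_v}{P(\tau)}\le0.
$$
Now apply the first claim to the rows.
\end{proof}

\begin{definition}[Survey]
A \emph{survey} is a randomized procedure that is told all sides and labels,
adaptively reads whole lines of $X$, and outputs a value from a finite set. It
may also be given the outputs of earlier surveys. It is \emph{light} if it
reads at most $4rq$ rows and $r$ columns in expectation, and its output has
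entropy at most $h$.
\end{definition}

The \emph{state} of a column $w$ is $\lambda_w=(\sigma_w,N_w,\ell_w)$, where
$N_w\subseteq V$ is its set of neighbors.

\begin{lemma}[Fixing global information]\label{lem:pin}
There is a survey that reads $O(tLrq)$ rows and $O(tLr)$ columns in
expectation, and whose output $\omega$ includes the row sides $\sigma_V$ and
satisfies
\begin{enumerate}
\item[(i)] $\frac1n\sum_{w\in W}I(\sigma_w,N_w;\omega\mid\sigma_V)\le1/L$;
\item[(ii)] $\frac1n\sum_{w\in W}I(\lambda_w;\xi\mid\omega)\le1/L$ for the
output $\xi$ of every light survey that is given $\omega$.
\end{enumerate}
\end{lemma}

\begin{proof}
Start with $\omega=\sigma_V$. While some light survey violates (ii), append its
output to $\omega$. After $j\ge1$ steps, $H(\omega\mid\sigma_V)\le jh$. The
pairs $(\sigma_w,N_w)$ are independent given $\sigma_V$, so the average in (i)
is at most $jh/n$. By the chain rule,
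$$
        \frac jL<\frac1n\sum_wI(\lambda_w;\omega\mid\sigma_V)
        \le\frac{jh}n+t\le\frac j{2L}+t.
$$
Thus the process stops after fewer than $2tL$ steps, and then $jh/n\le1/L$.
\end{proof}

\paragraph{Trials.}
Sample $G$ and $\omega$. Independently choose a uniform $s$-set $Z\subseteq W$,
the \emph{hub}. A \emph{trial} uses fresh randomness to do the following.
\begin{enumerate}
\item Choose a uniform column $u\in W$ and a uniform $k$-set $S\subseteq V$.
Let $\lambda=(\sigma,N,\ell)$ be the state of $u$. Draw a \emph{virtual state}
$\lambda'=(\sigma',N',\ell')$ from the conditional law of $\lambda_u$ given
$(\omega,u)$. Put $B=(N\cup N')\cap S$.

\item If $\sigma\ne\sigma'$ and $|B|\le2q$, let $D$ be the lexicographically
first nonempty subset of $B$ such that
\begin{equation}\label{eq:D}
        |D\cap N|=|D\cap N'|,\qquad
        N\triangle D\in A_u(\ell),\qquad N'\triangle D\in A_u(\ell').
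\end{equation}
If either condition fails or no such set exists, put $D=\emptyset$.

\item For $v\in D$, let $a_v=X_{v,Z}$. Toggle entry $u$ in a copy of row $v$.
Draw $a'_v$ from the prior of $X_{v,Z}$, conditioned on this copy lying in
$A_v(\ell_v)$ once its entries in $Z$ are replaced by $a'_v$. If that event has
probability zero, put $a'_v=\bot$. Write $a=(a_v)_{v\in D}$ and
$a'=(a'_v)_{v\in D}$.
\end{enumerate}
The trial is \emph{live} if $D\ne\emptyset$, $u\notin Z$, and all $a_v,a'_v$
differ from $\bot$ and have at most $2sp$ ones. A live trial has
\emph{direction} $\theta=\sigma$ and \emph{record} $\Phi=(u,D,a^0,a^1)$, where
$a^\sigma=a$ and $a^{\sigma'}=a'$. Thus the record does not mark which of the
two arrays is real. Any other trial has $\theta=0$ and $\Phi=(u,D,a)$.

Run $r$ trials, independently given $(G,\omega,Z)$. In the next two lemmas we
study one of them, and $\Xi$ denotes $Z$, its sides $\sigma_Z$, and the records
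and directions of all the other trials.

We note two estimates. By Chernoff's bound, every row has at most $2sp$ ones in
$Z$, except with probability $ne^{-sp/3}$. Hence
\begin{equation}\label{eq:entropy}
        H(\Xi)=O(rqsp\log n)=O(t^{10}L^{12}\log n)=o(h).
\end{equation}
Also, $\Xi$ is the output of a survey that reads only the column $u$ and the
rows $D$ of each other trial. The choice of these lines does not depend on $Z$.
Extend the set $S$ of our trial to a uniform $k^+$-set $S^+\subseteq V$. The
lines read for $\omega$ and $\Xi$ are independent of $(S^+,Z,u)$, so
\begin{equation}\label{eq:avoid}
        \Pr[\text{one of them lies in }S^+\cup Z\cup\{u\}]
        =O\!\left(\frac{tLr(qk^++s)}n\right)
        =O\!\left(\frac{t^{12}L^{16}}n\right)=o(1).
\end{equation}

For a row $v$, let $\kappa_v$ consist of $\ell_v$ and the entries of that row
outside $Z\cup\{u\}$. Put
$$
        \Theta=\bigl(\omega,\Xi,u,S,(\kappa_v)_{v\in B}\bigr).
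$$

\begin{lemma}[Symmetry of a trial]\label{lem:sym}
$(\Theta,\lambda,\lambda',a,a')\approx(\Theta,\lambda',\lambda,a',a)$.
\end{lemma}

\begin{proof}
The event $u\in Z$ has probability $s/n=o(1)$, and we discard it where needed.
We first prove the symmetry without $a$ and $a'$.

\medskip\noindent\emph{Step 1: the neighbors in $S$ look like random rows.}
Apply Lemma~\ref{lem:block} to the block $S^+\times(Z\cup\{u\})$, with exterior
$Y$. Averaged over $S^+$, the divergence from the product of the column fiber
laws is at most $k^+t$. Given the block, $u$ is a uniform choice among its
$s+1$ columns. By Lemma~\ref{lem:sample}, the law of the segment of $u$ given
$Y$ has expected divergence at most $k^+t/s=1/L$ from $\nu_u$.

Stop the surveys for $\omega$ and $\Xi$ if they are about to read a line that
meets the block. Given $(Y,Z,u,S^+)$, the stopped surveys are independent of
the entries in the block. By \eqref{eq:avoid}, stopping changes their outputs
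with probability $o(1)$. Put $\Pi=(Y,\omega,\Xi,u,S,S^+)$. It follows that
replacing the segment in $\lambda$ by a fresh sample from $\nu_u$ changes the
law of $(\Pi,\lambda)$ by $o(1)$.

The divergence of $\nu_u$ from the prior is $\log(1/\alpha_u)$, whose
expectation is at most $t$. The set $S$ is uniform inside $S^+$. By
Lemma~\ref{lem:sample}, the marginal of $\nu_u$ on $S$ therefore has expected
divergence at most $tk/k^+=1/L$ from its prior.

Let $F\subseteq S$ contain each row independently with probability $p$, and let
$F_\sigma$ be its rows on side $\sigma$. Then $F_\sigma$ is a sample from that
prior. Define $\Psi(\lambda,F)$ by keeping $\sigma$, $\ell$ and
$N\setminus S^+$, and drawing the segment from $\nu_u$ conditioned on meeting
$S$ exactly in $F_\sigma$. If this is impossible, use $F_\sigma$ as the
segment. We have shown that $(\Pi,\lambda)\approx(\Pi,\Psi(\lambda,F))$.

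Apart from its arguments, $\Psi$ needs only $(\omega,u,S,S^+)$. Given this
tuple, $\lambda'$ has the same law as $\lambda$ and is independent of
$(\Pi,\lambda,F)$. So the same replacement applies to $\lambda'$. With an
independent copy $F'$ of $F$ inside $S$, we get
\begin{equation}\label{eq:replace}
        (\Pi,\lambda,\lambda')\approx
        \bigl(\Pi,\Psi(\lambda,F),\Psi(\lambda',F')\bigr).
\end{equation}

\medskip\noindent\emph{Step 2: exchanging the states.}
Let $\xi$ consist of $\Xi,S,S^+,F,F'$, and the labels and entries of the rows
in $F\cup F'$. The expected number of these rows is at most $2q$. By
\eqref{eq:entropy},
$$
        H(\xi)\le o(h)+O\bigl(k^+\log n+qt+qnp\log n\bigr)=o(h),
$$
where we used $qnp\log n=n\log n/(tL^3)$. Thus $\xi$ is the output of a light
survey, and $u$ is independent of $(G,\omega,\xi)$. By Lemma~\ref{lem:pin}(ii),
$I(\lambda;\xi\mid\omega,u)\le1/L$.

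Consequently, the law of $(\omega,\xi,u,\lambda,\lambda')$ is within $o(1)$ of
the law in which $\lambda$ and $\lambda'$ are both drawn independently from
$\law(\lambda_u\mid\omega,u)$. The latter law is invariant under exchanging
$(\lambda,F)$ with $(\lambda',F')$.

Now compute $\Theta$ from the right side of \eqref{eq:replace}. There
$B=F_\sigma\cup F'_{\sigma'}$, so all the required $\kappa_v$ can be read from
$\xi$ and $u$. The exchange fixes this value of $\Theta$ and swaps the two
resampled states. Hence
\begin{equation}\label{eq:swap}
        (\Theta,\lambda,\lambda')\approx(\Theta,\lambda',\lambda).
\end{equation}

\medskip\noindent\emph{Step 3: the hub entries.}
Apply Lemma~\ref{lem:block} to the block $V\times Z$, with exterior $Y'$. The
expected divergence from the product of the row fiber laws is at most $st$.
Stop the surveys for $\omega$ and $\Xi$ if they are about to read a column of
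$Z$. Given $Y'$, $Z$ and their coins, they form a decision tree that queries
row segments. By the chain rule, conditioned also on its leaf, the unread
segments have expected divergence at most $st$ from the product of their fiber
laws. The set $S$ is independent of all this. By Lemma~\ref{lem:sample}, the
unread segments in $S$ have expected divergence at most $stk/n=o(1)$. By
\eqref{eq:avoid}, with probability $1-o(1)$ no survey is stopped and no row of
$S$ is read.

The pair $(u,\lambda')$ is drawn from $\omega$ with fresh coins. Together with
$(Y',\omega,\Xi,S)$, it determines $\Theta$, $\lambda$ and $D$. So, at a cost
of $o(1)$, we may generate the $a_v$, $v\in D$, independently from their fiber
laws.

When $D\ne\emptyset$, the sets $N$ and $N'$ lie on different sides, so each
$v\in D$ belongs to exactly one of them. Thus $a_v$ is now drawn subject to the
label and entries in $\kappa_v$, with entry $u$ equal to $\mathbf1[v\in N]$.
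The string $a'_v$ is drawn by the same rule with $\mathbf1[v\in N']$. The prior
depends only on $\sigma_v$ and $\sigma_Z$, which are part of $\Theta$, and the
definition of $D$ is symmetric in the two states. The lemma now follows from
\eqref{eq:swap}.
\end{proof}

\begin{lemma}[The direction is hidden]\label{lem:hidden}
$H(\theta\mid\Phi,\Xi,\omega)\ge1/2-o(1)$.
\end{lemma}

\begin{proof}
We first show that $D\ne\emptyset$ with probability $1/2-o(1)$. By
Lemma~\ref{lem:pin}(i) and data processing, the mutual information between
$(\sigma,N)$ and $(\sigma',N')$ given $(\sigma_V,u)$ is at most $1/L$. So the
law of $(u,S,\sigma,N,\sigma',N')$ is within $o(1)$ of the reference law in
which the two pairs are independent samples of a column given $\sigma_V$.

In the reference law, $\sigma\ne\sigma'$ with probability $1/2$. Condition on
such values and average over the row sides. Each row independently lies in $N$
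alone with probability $p/2$, in $N'$ alone with probability $p/2$, and
otherwise in neither. With probability $1-o(1)$, both $|N\cap S|$ and
$|N'\cap S|$ lie in $[q/4,q]$. Condition on such sizes and on $u$, $S$, $B$,
$N\setminus S$ and $N'\setminus S$. Then $Q=N\cap S$ is uniform among the
subsets of $B$ of its size, and there are at least $2^{q/4}$ of these.

For labels $l,l'$, let $\mathcal Q(l,l')$ be the family of those subsets
$\widetilde Q$ for which
$$
        (N\setminus S)\cup\widetilde Q\in A_u(l),\qquad
        (N'\setminus S)\cup(B\setminus\widetilde Q)\in A_u(l').
$$
Call $Q$ \emph{isolated} if $\mathcal Q(l,l')=\{Q\}$ for some $l,l'$ of length
at most $t\sqrt L$. Each pair of labels isolates at most one set, so $Q$ is
isolated with probability at most $2^{2t\sqrt L-q/4}=o(1)$.

Return to the actual trial. By Markov's inequality, both $\ell$ and $\ell'$
have length at most $t\sqrt L$ with probability $1-o(1)$. When
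$\sigma\ne\sigma'$, we have $Q\in\mathcal Q(\ell,\ell')$. So with probability
$1/2-o(1)$, the sides differ, $|B|\le2q$, and this family has a second member
$\widetilde Q$. Then $Q\triangle\widetilde Q$ satisfies \eqref{eq:D}, and
$D\ne\emptyset$.

The strings $a_v$ are never $\bot$, and with probability $1-o(1)$ they all have
at most $2sp$ ones. By Lemma~\ref{lem:sym}, both properties hold for the $a'_v$
with probability $1-o(1)$. Hence the trial is live with probability $1/2-o(1)$.

The exchange in Lemma~\ref{lem:sym} preserves liveness. On a live trial it
fixes $(\Phi,\Xi,\omega)$ and flips $\theta$. Thus
$\eta=\Pr[\theta=1\mid\Phi,\Xi,\omega]$ satisfies
$\E[\mathbf1_{\rm live}\,|2\eta-1|]=o(1)$. The binary entropy of $\eta$ is at
least $1-|2\eta-1|$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:simul}]
Index the trials by $i\in[r]$, and now write $\Phi=(\Phi_i)_i$ and
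$\theta=(\theta_i)_i$. Put $C=(Z,\sigma_Z,\sigma_V)$. Lemma~\ref{lem:hidden}
and the chain rule give
\begin{equation}\label{eq:many}
        H(\theta\mid\Phi,C)\ge(1/2-o(1))r.
\end{equation}
We reveal three more pieces of information, each at a cost of $o(r)$ bits.

First, call a live trial \emph{separate} if no other trial has the same column
and its set $D_i$ is disjoint from every other $D_j$. The records determine
which trials are separate. Since $D_i\subseteq S_i$ and $|D_j|\le2q$, a trial
is live but not separate with probability at most $r(1+2qk)/n=o(1)$. So the
directions of all trials that are not separate have entropy $o(r)$ given
$\Phi$.

Second, the labels of the hub have entropy at most $st=r/L$ given $Z$.

Third, let $J=\bigcup_iD_i$, and let $P=X_{V\setminus J,Z}$ be the rest of the
hub columns. Let $\Lambda$ consist of all pairs $(u_i,D_i)$ and the labels of
the rows in $J$. Since $J\subseteq\bigcup_iS_i$, we have
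$H(\Lambda)=O(rq\log n+rkt)=O(rkt)$. Given the sides and $\Lambda$, the matrix
$X$ has expected divergence at most $H(\Lambda)$ from its prior. By the chain
rule, so does $X_{V\setminus J,W}$ given the sides, $\Lambda$ and $X_{J,W}$.
The hub is independent of $(G,\Lambda)$, because the first two steps of a trial
do not use it. Apply Lemma~\ref{lem:sample} to the columns. Given the sides,
$\Lambda$, $X_{J,W}$ and $Z$, the expected divergence of $P$ from its prior is
$$
        O(rkt\cdot s/n)=o(r).
$$
The tuple $(\Phi,\theta,C)$ is generated from these conditioning variables with
fresh coins, and the prior of $P$ is determined by $(\Phi,C)$. By convexity,
$I(\theta;P\mid\Phi,C)=o(r)$.

By \eqref{eq:many}, $\theta$ still has positive entropy after all this is
revealed. So there are two outcomes, with graphs $G$ and $\widetilde G$, that
have the same records, hub, hub labels and matrix $P$, and whose directions
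differ exactly on a nonempty set $\Delta$ of separate trials.

Starting from $G$, carry out the move of each trial $i\in\Delta$ in the first
outcome. That is, toggle the edges between $u_i$ and $D_i$, and replace
$X_{v,Z}$ by $a'_v$ for every $v\in D_i$. The moves use distinct columns
$u_i\notin Z$ and disjoint sets of rows. Call the resulting graph $G'$. We
check that every vertex remains compatible with its label in $G$.
\begin{itemize}
\item For $u_i$ with $i\in\Delta$, this is \eqref{eq:D}.
\item For $v\in D_i$ with $i\in\Delta$, this is the definition of $a'_v$.
\item Each hub column is the same in $G'$ as in $\widetilde G$. Outside $J$,
both are given by $P$. On $D_i$ with $i\notin\Delta$, both are given by the
common record and direction. On $D_i$ with $i\in\Delta$, both are given by
$a^{1-\theta_i}$. The hub labels in $G$ and $\widetilde G$ agree, so
Lemma~\ref{lem:rect}(a) applies.
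\item All other vertices keep their neighborhoods.
\end{itemize}
By \eqref{eq:D}, each $D_i$ with $i\in\Delta$ contains a row on the side
opposite to $u_i$, and $G'$ joins this row to $u_i$. Thus $G$ is disconnected
and $G'$ is connected, contrary to Lemma~\ref{lem:rect}(c).

Hence $T>tn=\Omega(n^{13/12}/\log^3n)$. This is the bound for coordinator
protocols, and \eqref{eq:T} gives the bound for broadcast.
\end{proof}

\section{A matching algorithm for single start}

The algorithm saves messages on dense graphs by compressing neighborhoods. Each
vertex of large degree sends its neighborhood to a nearby center, which removes
the vertices that it has seen before.

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
The token performs a depth-first search. When it first reaches $v$, this vertex
computes a list $U_v\subseteq N(v)$, passes the token to each member in turn,
and then returns it. A vertex that was visited before returns the token at
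once.

If $|N(v)|\le\sqrt n$, then $U_v=N(v)$. Otherwise $v$ asks
$\lceil\sqrt n\rceil$ of its neighbors whether they have been \emph{claimed}.
If none has, then $v$ claims them all and is its own center. If one has, then
the vertex that claimed it is the center of $v$. In either case the center is
at most two hops away. Now $v$ sends $N(v)$ to its center. The center replies
with the list $U_v$ of those members that occurred in no neighborhood it
received earlier.

Every neighbor of a visited vertex appears on the list of some visited vertex,
so the search reaches the whole graph. Distinct centers claim disjoint sets, so
there are at most $\sqrt n$ centers. Each center lists each vertex at most
once. The questions, claims, replies and token moves therefore take
$O(\min\{m,n^{3/2}\})$ messages.

A neighborhood of size $d_v$ can be encoded in $\log\binom n{d_v}+O(\log n)$
bits, and
$$
        \sum_v\log\binom n{d_v}\le\log\binom{n^2}{2m}
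        =O\!\left(m\log\frac{n^2}m\right).
$$
The total is $O(\min\{m,n^{3/2}\}+m\log(n^2/m)/\log n)$ messages. The second
term is $\Omega(m)$ if $m\le n^{7/4}$ and $\Omega(n^{3/2})$ otherwise, so it
dominates. By acknowledging messages we can keep only one in transit at a time.
The algorithm then works asynchronously, and its number of rounds is at most
its number of messages.
\end{proof}

\paragraph{Statement on AI use.}
This paper, including its proofs, was written by an AI system. It has not been
independently refereed.

\end{document}
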